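\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cs}{\mathfrak{C}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\lay}[1]{\langle #1\rangle}
\newcommand{\NF}{\mathrm{NF}}
\newcommand{\ar}{\mathrm{ar}}

\title{The Dehn exponents of finitely presented simple groups\\ are dense in $[2,3]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brady and Bridson proved that the numbers $\alpha$ for which $n^\alpha$ is a Dehn function are dense in $[2,\infty)$ \cite{BB}. For infinite finitely presented simple groups the only known exponent was $2$, attained for instance by Thompson's group $T$ \cite{Mig}. Zaremsky \cite{Zar} used R\"over--Nekrashevych groups to find simple groups with at least exponential Dehn function, and raised the problem of finding upper bounds in that family. In this paper, we give such bounds in the finite-state case and compute the Dehn functions of two subfamilies exactly. It follows that every rational number in $(2,3)$, and every rational number above $2+\sqrt2$, is the Dehn exponent of a finitely presented simple group.
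\end{abstract}

\tableofcontents

\section{Introduction}
Call $\alpha$ a Dehn exponent if some finitely presented group has Dehn function equivalent to $n^\alpha$. There are no such exponents between $1$ and $2$, and N.~Brady and M.~Bridson \cite{BB} showed that this is the only gap. All rational numbers above $2$ occur \cite{BBFS}. By the work of M.~Sapir, J.-C.~Birget and E.~Rips \cite{SBR} and of A.~Olshanskii \cite{Ols}, so does every number above $2$ that can be computed fast enough. None of the groups in these constructions is simple, and it is natural to wonder whether simple groups leave a second gap.

Few simple groups have a known Dehn function. The Burger--Mozes groups \cite{BM} are quadratic. V.~Guba gave polynomial bounds for Thompson's groups $T$ and $V$ \cite{GubaFTV}, and later showed that $F$ is quadratic \cite{GubaF}. M.~Migliorini \cite{Mig} proved that $T$ is quadratic too, and A.~Lorrain \cite{Lor} lowered the bound for $V$ to $n^6$. At the other end, M.~Zaremsky \cite{Zar} found finitely presented simple groups whose Dehn function is at least exponential, and the recently announced proof of the Boone--Higman conjecture \cite{OAI} gives examples beyond any recursive bound. To our knowledge, no simple group was known to have a Dehn exponent larger than $2$.

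Zaremsky's examples have finite index in R\"over--Nekrashevych groups $V_d(G)$. He left open whether they are exactly exponential, and proposed to bound the Dehn function of $V_d(G)$ from above in general. The closest results since then are a general bound for group actions by C.~Llosa Isenrich and J.~Weis \cite{LW}, which needs a finite index condition on stabilisers, and polynomial bounds by Weis \cite{Weis} on the \emph{homological} filling functions of $V_d(G)$ for \emph{finite} $G$.

We bound the Dehn function of $V_d(G)$ for every finite-state group $G$ that is finitely presented or contracting (Theorem~\ref{thm:general}). In particular, R\"over's group has a polynomial Dehn function and Zaremsky's groups have an exponential one. We then let $G$ be $\Z^2$ or the lamplighter group, and find that the exact answer depends on how $G$ acts on the tree. This produces simple groups for all rational exponents in $(2,3)$ and in $(2+\sqrt2,\infty)$ (Theorem~\ref{thm:main}). So simple groups have no gap above the quadratic function. We do not know what happens in the interval $[3,2+\sqrt2]$.

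Section~\ref{sec:Vd} prepares some short words in the Higman--Thompson group $V_d$. Section~\ref{sec:VG} treats the relations of $V_d(G)$ for general $G$. The hardest part is Section~\ref{sec:layers}, where we handle long powers of the generators of $\Z^2$. In Section~\ref{sec:dehn} we match upper and lower bounds and prove the main theorem.

\subsection{Presentations for the R\"over--Nekrashevych groups}
Let $X$ be an alphabet with $d\ge2$ letters, fix a letter $o\in X$, and put $\Cs=X^\omega$. We use the same symbol for a finite word $u$ and for the \textbf{cone} $u\Cs$. A \textbf{partition} is a finite partition of $\Cs$ into cones. Its cardinality is $1$ modulo $d-1$. Maps are composed from right to left, and $[g,h]=ghg^{-1}h^{-1}$.

A group $G$ of automorphisms of the tree $X^*$ is \textbf{self-similar} if it contains the \textbf{sections} $g|_u$ of its elements, which are defined by $g(u\xi)=g(u)\,g|_u(\xi)$. We always assume that $G$ is finitely generated and \textbf{finite-state}. This means that it has a finite generating set $S=S^{-1}$, with $1\notin S$, such that $s|_x\in S\cup\{1\}$ for all $s\in S$ and $x\in X$. The rule $(gh)|_x=g|_{h(x)}h|_x$ then assigns to each word $r$ in $S$ a word $r|_x$ that is no longer than $r$. The group is \textbf{contracting} if there is a finite set which, for every $g\in G$, contains $g|_u$ for all but finitely many $u$.

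\begin{definition}[tables]
A cone $u$ is \textbf{regular} for a homeomorphism $\gamma$ of $\Cs$ if $\gamma(u\xi)=u'g(\xi)$ for some cone $u'$ and some $g\in G$. We then write $\gamma(u)=u'$ and $\gamma|_u=g$. If $g=1$, we say that $\gamma$ maps $u$ \textbf{canonically}. A \textbf{table} for $\gamma$ is a partition into regular cones. The homeomorphisms that have a table form the group $\Gamma=V_d(G)$. For trivial $G$ this is $V_d$, and by a table for an element of $V_d$ we mean one whose cones are mapped canonically.
\end{definition}

For disjoint cones $u,u'$, the \textbf{transposition} $(u\ u')$ exchanges them canonically and fixes everything else. For $g\in G$, the element $g_u$ acts as $g$ on $u$ and fixes everything else. Our generators for $\Gamma$ are
\begin{itemize}
\item the transpositions of cones of length at most $3$, and
\item the \textbf{label letters} $s_o$ for $s\in S$, where $(s^{-1})_o$ is read as the inverse of $s_o$.
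\end{itemize}
A \textbf{$V$-word} is a word without label letters. By Lemma~\ref{lem:transp}, the $V$-words represent all of $V_d$, so these elements do generate $\Gamma$. As relators we take all words of length at most $L$ that represent the identity, where $L$ is a large constant. Our upper bounds will show that this is a presentation for the groups we consider.

\begin{definition}[adapted partitions]
A cone is \textbf{adapted} to the word $w=s_n\cdots s_1$ if it is regular for every $s_t\cdots s_1$. A partition is adapted if all its cones are.
\end{definition}

Each generator has finitely many irregular cones. If $u$ is not adapted to $w$, then at the first step where regularity fails the image of $u$ is one of these, and that image determines $u$. So only $O(n)$ cones are not adapted. Hence the maximal adapted cones form a partition $P(w)$ with $O(n)$ cones, and every adapted partition refines $P(w)$.

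\subsection{Dehn functions and van Kampen diagrams}
We refer to \cite{Bri} for the basic theory. Following \cite{Lor}, we write $\|u=v\|$ for the least number of cells in a van Kampen diagram with boundary $uv^{-1}$, and call it the \textbf{area} or \textbf{cost} of the equation. The Dehn function $\delta(n)$ is the largest value of $\|w=1\|$ over the words $w$ of length at most $n$ that represent the identity. We write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn+C$ for some $C$, and $f\sim g$ if this holds both ways. Up to $\sim$, the Dehn function does not change under passing to another finite presentation or to a subgroup of finite index.

The symbol $O(\cdot)$ denotes an upper bound up to a constant that depends only on the action of $G$. The symbol $\tO(\cdot)$ also allows a bounded power of $\log n$. Logarithms have base $2$ unless stated otherwise.

\subsection{Two families of examples}\label{subs:families}
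Fix $\lambda\ge2$ and put $\Lambda=\{0,\dots,\lambda-1\}$. We say that a tree automorphism $s$ \textbf{counts} in a $\Lambda$-coordinate of the first letter if it adds $1$ to that coordinate modulo $\lambda$, with section $s$ when the coordinate was $\lambda-1$ and trivial section otherwise. Letters that are not mentioned below are fixed and have trivial section.

\begin{definition}[the first family]
Let $\mu\ge1$ and $X=\Lambda^2\sqcup E_a\sqcup E_b\sqcup\{e\}$, where $E_a$ and $E_b$ are copies of $\Lambda\times\{1,\dots,\mu\}$. Let $a$ count in the first coordinate of $\Lambda^2$ and of $E_a$. Let $b$ count in the second coordinate of $\Lambda^2$ and in the first coordinate of $E_b$. We put $G=\langle a,b\rangle$ and $\Gamma_1(\lambda,\mu)=V_d(G)$, and we write
\[
X_a=\Lambda^2\sqcup E_a,\qquad X_b=\Lambda^2\sqcup E_b,\qquad q=|X_a|=|X_b|=\lambda^2+\lambda\mu,\qquad p=\log_\lambda q>2 .
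\]
\end{definition}

The word $[a,b]$ fixes every letter. Its section is $[a,b]$ at $(0,0)\in\Lambda^2$, and is freely trivial at all other letters. So $a$ and $b$ commute, and the action on $E_a^*$ and $E_b^*$ shows that $G\cong\Z^2$.

\begin{definition}[the second family]
Let $\mu\ge2$ and $X=(\Lambda\times\{1,\dots,\mu\})\sqcup\{e,e'\}$. Let $a$ count in the first coordinate. Let $b$ exchange $e$ and $e'$ with trivial sections, and fix each letter $(0,k)$ with section $b$. We put $G=\langle a,b\rangle$, $\Gamma_2(\lambda,\mu)=V_d(G)$ and $\alpha=\log_\lambda(\lambda\mu)$.
\end{definition}

Here $G$ is the lamplighter group $\Z/2\wr\Z$, by Lemma~\ref{lem:lamp}. Intransitive actions of this general kind are studied in \cite{DSS}.

\subsection{General strategy}
We take our plan from \cite{Lor}, which builds on \cite{GubaFTV}. One cuts a word in half and multiplies the two normal forms. When many small diagrams are stacked, one does not add up their areas. Instead, one merges the parts that lie in a well understood subgroup into a few large regions, and checks that these have short boundaries. In \cite{Lor} that subgroup is $F$. For us it is $V_d$.

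To get exact exponents we need two further ingredients. The first is a compressed way to write a power of $a$ on many cones at once, in the spirit of the shortcuts of \cite{Young}. The second is a lower bound. In the first family, a word of length $n$ can place $[a^m,b^m]$, with $m=n^{1-1/p}$, on $n$ different cones, and a signed area shows that these commutators must be paid for separately.

\section{\texorpdfstring{Words in the Higman--Thompson group $V_d$}{Words in the Higman-Thompson group}}\label{sec:Vd}
We start with word lengths. For $d=2$, the last bound in the following lemma is due to Birget \cite{Bir}.

\begin{lemma}\label{lem:transp}
\begin{enumerate}
\item[(i)] The transposition $(u\ u')$ is represented by a $V$-word of length $O(|u|+|u'|)$.
\item[(ii)] Let $v\in V_d$ have a table with $N$ cones, and be the identity outside a union of $k$ disjoint cones of length at most $D$. Put $N'=N+k(D+1)$. Then $v$ is a product of $O(N')$ transpositions of cones that lie in this union and have length at most $D+O(\log N')$.
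\end{enumerate}
In particular, an element of $V_d$ with a table of $N$ cones has a $V$-word of length $O(N\log N)$.
\end{lemma}
\begin{proof}
For (i), suppose that $|u|\ge|u'|$ and $|u|>3$, and let $z$ be the prefix of $u$ of length $3$. At most $d+1$ of the $d^2$ cones of length $2$ meet $z$ or $u'$, so some such cone $y$ meets neither. Conjugating by the generator $(z\ y)$ shortens $u$ and does not lengthen $u'$. Now use induction.

For (ii), refine the table so that $v$ maps the leaves of one forest, rooted at the $k$ cones, canonically onto the leaves of another. Both have $O(N')$ leaves. Let $B_i$ be the forest obtained by adding $i$ carets below the first root, in breadth-first order. A forest that strictly contains $B_i$ has a caret at some leaf $u$ of $B_i$. Transposing $u$ with the leaf that is split in $B_{i+1}$, if they differ, turns it into a forest that contains $B_{i+1}$. In this way we carry both forests to the same $B_i$. What is left of $v$ is a permutation of the leaves of $B_i$.
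\end{proof}

For every nonempty word $u$ we fix a $V$-word $f_u$ of length $O(|u|)$ that maps $o$ canonically onto $u$; at most two transpositions are needed. From now on $s_u$ is a notation for the word $f_us_of_u^{-1}$, and so its definition costs nothing. For a word $r$ in $S$, the word $r_u$ is freely equal to $f_ur_of_u^{-1}$.

We will also use the following fact freely. Suppose that two families of cones have the same cardinality, and that each is a proper subset of a partition with at most $N$ cones. Then any bijection between them is realised canonically by an element of $V_d$ with a table of at most $N$ cones. Indeed, the smaller partition can be refined outside the family until the sizes agree.

Next we store many copies of $\Cs$ inside $\Cs$, so that adding or removing a few of them is a small change. Let $I\subseteq\{1,\dots,2^D\}$ be nonempty with $|I|\equiv1\pmod{d-1}$. We call its elements \textbf{wires}. A \textbf{split} replaces a wire $i$ by $d$ new wires $j_x$, one for each $x\in X$. It is the map $I\times\Cs\to I'\times\Cs$ that sends $(i,x\xi)$ to $(j_x,\xi)$ and fixes the other wires.

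\begin{lemma}\label{lem:layout}
There are homeomorphisms $\Phi_I\colon I\times\Cs\to\Cs$, depending only on $I$ and $D$, that map each wire canonically onto a cone of length at most $D$, and such that $\Phi_{I'}\sigma\Phi_I^{-1}\in V_d$ has a table with $O(D)$ cones for every split $\sigma$.
\end{lemma}
\begin{proof}
We attach to each dyadic subinterval $J$ of $\{1,\dots,2^D\}$ a list of at most $d-1$ trees, whose leaves are the elements of $I\cap J$. For a single point the list has one entry or none. For a longer interval, concatenate the lists of its two halves. If there are now at least $d$ trees, join the first $d$ of them under a new root. The list of the whole interval has length $1$ modulo $d-1$, so it is a single tree. This tree has depth at most $D$ and defines $\Phi_I$.

A split involves $d+1$ wires. The remaining numbers form at most $(d+1)D$ dyadic intervals, and these have the same lists for $I$ and $I'$. The roots of the trees in those lists, together with the children of the wire $i$, give the table.
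\end{proof}

\section{\texorpdfstring{Relations in $V_d(G)$}{Relations in Vd(G)}}\label{sec:VG}
\subsection{Relations between circuits}
We now add the label letters. The following objects are the strand diagrams of Belk and Matucci \cite{BMa}, with labels and with a chosen order on their vertices.

\begin{definition}[circuits]
A \textbf{gate} is a split, the inverse of a split (a \textbf{merge}), or a \textbf{label}, which applies some $s\in S$ to one wire. A \textbf{circuit} is a composable sequence of gates.
\end{definition}

Labels will only occur when at least two wires are present. A gate $\gamma$ from $I$ to $I'$ gives the element $\Phi_{I'}\gamma\Phi_I^{-1}$ of $\Gamma$. For a split or a merge we represent it by a $V$-word of length $O(D^2)$. For a label we use the word $s_u$, where $u$ is the cone of the wire. In this way every circuit has a word. We use the following \textbf{moves}, none of which changes the map defined by a circuit.
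\begin{enumerate}
\item[(M1)] Exchange a split with a preceding merge or label on other wires.
\item[(M2)] Replace a label $s$ followed by a split of its wire into $(j_x)_x$ by the split into $(j_{s(x)})_x$, followed by the nontrivial labels $s|_x$ on the wires $j_{s(x)}$.
\item[(M3)] Cancel a merge against the inverse split that follows it.
\item[(M4)] Exchange two labels on different wires.
\end{enumerate}
Each generator of $\Gamma$ is given by a fixed circuit from one wire to one wire. For $s_o$ this is a split, a label and a merge. Replacing a generator by the word of its circuit also counts as a move. Every move is a true equation in $\Gamma$ of length $O(D^2)$, with at most $d+1$ label letters.

\begin{definition}[load]
The \textbf{load} of $w=s_n\cdots s_1$ is the maximum, over $\xi\in\Cs$, of the number of $t$ for which $s_t$ is a label letter and $s_{t-1}\cdots s_1(\xi)$ lies in the cone $o$.
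\end{definition}

\begin{lemma}\label{lem:flat}
Let $w=s_n\cdots s_1$ represent the identity and have load at most $K$, where $K\ge1$. Then $O(Kn^2)$ moves with $D=O(\log n)$, together with cyclic permutations, turn $w$ into the word of a circuit $H_n\cdots H_1$ of the following form. Its wires correspond to the cones of an adapted partition $P$ with $|P|=O(n)$. The block $H_t$ consists of the nontrivial labels among the sections $s_t|_{s_{t-1}\cdots s_1(u)}$, placed on the wires $u\in P$. Each wire has at most $K$ labels in total.
\end{lemma}
\begin{proof}
Replace each letter by its circuit. At any moment, a wire carries the set of points of $\Cs$ whose trajectories lie in it. There are $O(n)$ such sets. We number them, and name each wire by the set it carries. With these names, a merge followed by a split of the same wire can always be cancelled by (M3). The moves create no new sets. There are no clashes of names either, because wires present at the same moment carry disjoint sets. Since $w$ is the identity, the names at the two ends agree.

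Take the earliest split and move it backwards by (M1) and (M2). Either it cancels against the merge that produced its wire, or it reaches the start. In the second case, carry it to the end of the circuit by a cyclic permutation. Do this once for each of the original splits. Afterwards all remaining splits come after all merges and labels.

Now repeat the procedure with the remaining splits. This time none of them reaches the start. Otherwise a point of its wire would pass through a split and through no merge, and the circuit would map some cone onto a shorter one. This is impossible for the identity. So all splits disappear. The number of wires is the same at both ends, so all merges disappear too.

No move increases the number of labels met by a trajectory. A split that travels backwards therefore meets at most $K$ labels on its wire, and creates at most $dK$ new ones. There are $O(n)$ such passes. Hence the circuit always has $O(Kn)$ gates, and we use $O(Kn^2)$ moves.

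Finally, mark the places between consecutive letters of $w$, including the place between $s_n$ and $s_1$. Each mark starts with one wire, and a split that crosses it divides one of its wires. So the wires at each mark are the cones of a partition, and the block between two marks always expresses the letter $s_t$ in terms of these partitions. At the end each block consists of labels, at most one on each wire. This gives the stated description.
\end{proof}

For a word $r$ in $S$ that is trivial in $G$, put $A(r)=\|r_o=1\|$. Let $A(\ell)$ be the maximum of $A(r)$ over such words of length at most $\ell$.

\begin{lemma}\label{lem:load}
For $D=O(\log n)$, every move costs $O(\log^6n)$. If $w$ represents the identity, has length $n$ and has load at most $K$, where $K\ge1$, then
\[
\|w=1\|=O(K^2n^2\log^6n)+O(n)A(K).
\]
\end{lemma}
\begin{proof}
Let $f(\ell)\ge1$ be the largest area of a true equation of length at most $\ell$ with at most $d+1$ label letters. For now it may be infinite. Apply Lemma~\ref{lem:flat}, and sort the $O(Kn)$ labels by wire using (M4). Each wire then bears a word of length at most $K$ that is trivial in $G$. Hence
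\[
\|w=1\|\le CK^2n^2f(C\log^2n)+CnA(K),
\]
where $C$ does not depend on $L$. Take $K=d+1$ and $L\ge d+1$, so that $A(K)\le1$. We get $f(n)\le C'n^2f(C\log^2n)$. Choose $L$ so large that $C\log^2n<n$ and $C'(C\log^2n)^3\le n$ for all $n>L$. Since $f(n)=1$ for $n\le L$, induction gives $f(n)\le n^3$. Both claims follow.
\end{proof}

In particular, a true equation of length $n$ between $V$-words costs $\tO(n^2)$. We need an estimate of this strength, since the sextic bound would hide every exponent below $6$.

\subsection{Relations with label letters}
It remains to control $A$. If $G$ is not finitely presented, we do so by descending in the tree.

\begin{lemma}\label{lem:descend}
For every word $r$ in $S$ that is trivial in $G$,
\[
A(r)\le\sum_{x\in X}A(r|_x)+O(|r|^2).
\]
\end{lemma}
\begin{proof}
Replace each letter $s_o$ by $\rho_s\prod_x(s|_x)_{ox}$, where $\rho_s\in V_d$ permutes the cones $ox$ as $s$ permutes $X$. Move the factors $\rho_s$ to the left, where they cancel, and sort the labels by $x$. This uses $O(|r|^2)$ equations from a finite list, which we may assume to be relators. The result is $\prod_x(r|_x)_{ox}$.
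\end{proof}

\begin{theorem}\label{thm:general}
Let $G$ be a finitely generated, finite-state, self-similar group.
\begin{enumerate}
\item[(i)] If $G$ is finitely presented, then $\delta_{V_d(G)}(n)\preceq n^4\log^6n+n\,\delta_G(n)$.
\item[(ii)] If $G$ is contracting, then the Dehn function of $V_d(G)$ is bounded by a polynomial.
\end{enumerate}
\end{theorem}
\begin{proof}
A word of length $n$ has load at most $n$, so by Lemma~\ref{lem:load} it suffices to bound $A$. In case (i), we may assume that our relators include $r_o$ for every defining relator $r$ of $G$. Then $A\le\delta_G$.

In case (ii), enlarge $S$ so that $S\cup\{1\}$ contains the finite set from the definition of contraction. There is then a $k$ such that $(ss')|_u\in S\cup\{1\}$ for all $s,s'\in S$ and $|u|=k$. If $|r|\le\ell$, each of the words $r|_u$ can therefore be shortened to length $\lceil\ell/2\rceil$ by $O(\ell)$ relators. Applying Lemma~\ref{lem:descend} on $k$ levels gives $A(\ell)\le d^kA(\lceil\ell/2\rceil)+O(\ell^2)$. So $A$ is polynomially bounded.
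\end{proof}

Finite presentability in case (ii) is a theorem of Nekrashevych \cite{Nek}.

\begin{corollary}
R\"over's group \cite{Rov} has a polynomially bounded Dehn function. The simple groups of \cite{Zar} have exponential Dehn function.
\end{corollary}
\begin{proof}
R\"over's group is $V_2(G)$ for the Grigorchuk group $G$, which is contracting. Zaremsky's groups have finite index in $V_{m+2}(BS(1,m))$, for a finite-state action of $BS(1,m)$, and he proved that their Dehn function is at least exponential. The Dehn function of $BS(1,m)$ is exponential, so (i) gives the upper bound.
\end{proof}

\section{\texorpdfstring{$a$-words and $b$-words}{a-words and b-words}}\label{sec:layers}
Throughout this section $\Gamma=\Gamma_1(\lambda,\mu)$. A word of length $n$ can put labels of length $n^{1-1/p}$ on $n$ cones. Writing these labels out one by one gives words that are far too long to be commuted past each other. We will keep them compressed instead.

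Fix $n\ge2$. A word or a cone is \textbf{tiny} if its length is $\tO(1)$, and a word is \textbf{short} if its length is $\tO(n)$. A partition is \textbf{small} if it has $\tO(n)$ cones. An equation is \textbf{cheap} if it costs $\tO(n^2)$. Theorem~\ref{thm:general} and Lemma~\ref{lem:load} give two basic facts.
\begin{enumerate}
\item[(F1)] A true equation between tiny words costs $\tO(1)$.
\item[(F2)] A true equation between short words of bounded load is cheap.
\end{enumerate}
By Lemma~\ref{lem:transp}, an element of $V_d$ with a small table has a short $V$-word, and by (F2) it does not matter which one we choose. A chain of $\tO(1)$ cheap equations is cheap. In each chain below, the sizes of the partitions and the weights of the layers have one common bound, so the implied constants are uniform.

\subsection{Layers}
We state everything for $a$. The same holds for $b$, with $X_b$ in place of $X_a$. The starting point is the identity
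\begin{equation}\label{eq:spread}
a_y^{\lambda}=\prod_{x\in X_a}a_{yx}.
\end{equation}
It shows that $a_y^{\lambda^j}$ acts as $a$ on the $q^j$ cones of $yX_a^j$, and trivially elsewhere.

\begin{definition}[layers]
A family $Z$ of cones is \textbf{admissible} if it is a proper subset of a small partition. For such a family and $m\in\Z$, the \textbf{layer} $(Z,m)$ is the element $\prod_{z\in Z}a_z^m$. We only consider layers whose \textbf{weight} $|m||Z|^{1/p}$ is $\tO(n)$.

A \textbf{core} is a word $W=\prod_k a_{y_k}^{\lambda^{j_k}}$, where the $y_k$ are $\tO(1)$ disjoint tiny cones that do not cover $\Cs$. Its \textbf{carrier} is the family $\bigcup_ky_kX_a^{j_k}$. A \textbf{layer word} for $(Z,m)$ is a word $c^{-1}W^mc$, where $W$ is a core and $c$ is a short $V$-word that maps $Z$ canonically onto the carrier of $W$.
\end{definition}

Layer words exist, as one sees by writing $|Z|$ in base $q$. They are short, because $\lambda^{j_k}\le|Z|^{1/p}$. The next lemma says that we may choose them as we please.

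\begin{lemma}\label{lem:indep}
Any two layer words for $(Z,m)$ are cheaply equal.
\end{lemma}
\begin{proof}
We may assume that $m>0$. We first make the cores agree. By (F1), letters on disjoint tiny cones commute at cost $\tO(1)$. So we can cheaply pass between $W^m$ and $\prod_ka_{y_k}^{m\lambda^{j_k}}$. Also by (F1), conjugating letter by letter with a tiny $V$-word lets us replace the $y_k$ by any other cones of length $O(\log n)$ that are disjoint and do not cover $\Cs$. This conjugator is absorbed into $c$.

Suppose that $q$ of the exponents $j_k$ are equal to $j$. We arrange that the corresponding cones are the $yx$ with $x\in X_a$, for a cone $y$ disjoint from the other $y_k$. Then \eqref{eq:spread} cheaply replaces these factors by $a_y^{m\lambda^{j+1}}$. After $\tO(1)$ such steps the exponents $j_k$ are determined by the base $q$ expansion of $|Z|$. So we may assume that both words have the same core $W$.

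It remains to commute $W^m$ with a short $V$-word $z$ that permutes the carrier canonically. Write $z=z_1z_2$, where $z_1$ is a product of fewer than $|Z|$ transpositions of cones of the carrier, and $z_2$ is the identity on the carrier. The complement of the carrier is a union of $\tO(n)$ tiny cones. By Lemma~\ref{lem:transp}, $z_2$ is a product of $\tO(n)$ transpositions of tiny cones in that complement. Rewriting $z$ in this way is cheap by (F2).

Let $\tau$ be one of all these transpositions. It commutes with $W$ in $\Gamma$. Let $W_i$ be the product of the first $i$ letters $a_{y_k}$ that are applied in $W$, and put $\tau_i=W_i\tau W_i^{-1}$. The element $W_i$ maps each cone of $\tau$ onto a cone of the same length. Its section there is $1$ or $a$ for a cone of the carrier, and is $1$ for a cone in the complement. So $\tau_i$ is a transposition of tiny cones, conjugated by at most one label on a tiny cone. In particular it has a tiny word. We obtain the diagram
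\begin{center}
\begin{tikzpicture}
\fill[blue!15] (0,0) rectangle (3,1.2);
\fill[blue!15] (6.5,0) rectangle (8,1.2);
\draw (0,0) rectangle (8,1.2);
\foreach \x in {1.5,3,6.5} {\draw (\x,0)--(\x,1.2);}
\node[left] at (0,0.6) {$\tau$};
\node[right] at (8,0.6) {$\tau$};
\node[left] at (1.5,0.6) {$\tau_1$};
\node[left] at (3,0.6) {$\tau_2$};
\node at (4.75,0.6) {$\cdots$};
\node[above] at (4,1.2) {$W$};
\node[below] at (4,0) {$W$};
\end{tikzpicture}
\end{center}
in which every square costs $\tO(1)$ by (F1). Placing $m$ copies side by side shows that $\|\tau W^m=W^m\tau\|=\tO(n)$. There are $\tO(n)$ transpositions, so the total is $\tO(n^2)$.
\end{proof}

We write $\lay{Z,m}$ for any layer word for $(Z,m)$, and add a subscript $a$ or $b$ when needed.

\begin{lemma}\label{lem:rules}
The following equations are cheap, whenever the layers in them are defined.
\begin{enumerate}
\item[(i)] $\lay{Z,m}\lay{Z,m'}=\lay{Z,m+m'}$.
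\item[(ii)] $\lay{Z,m}\lay{Z',m}=\lay{Z\cup Z',m}$, if $Z\cap Z'=\emptyset$ and $Z\cup Z'$ is admissible. Under the same assumptions, $\lay{Z,m}_a$ commutes with $\lay{Z',m'}_a$ and with $\lay{Z',m'}_b$.
\item[(iii)] $v\lay{Z,m}v^{-1}=\lay{v(Z),m}$, if $v$ is a short $V$-word that maps the cones of $Z$ canonically.
\item[(iv)] $\lay{Z,\lambda m}=\lay{ZX_a,m}$.
\end{enumerate}
Moreover, $\lay{Z,\pm1}$ is cheaply equal to a short word of load at most $1$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:indep} lets us choose the words. In (i) use the same $c$ and $W$ three times. In (ii) use a single $c$ that maps $Z$ and $Z'$ onto the carriers of two cores on disjoint cones, and commute letter by letter. In (iii) the left side is a layer word for the right side. In (iv) raise every $j_k$ by one and reorder the letters.

For the last claim, expand each factor $a_y^{\lambda^j}$ of the core one level at a time, using \eqref{eq:spread}. On level $i$ we expand $q^i$ powers, at a cost of $\tO(\lambda^{2(j-i)})$ each. Since $q>\lambda^2$, the total is $\tO(q^j)$. We end with $c^{-1}\bigl(\prod_ua_u\bigr)c$, where $u$ runs through the carrier. This word is short and has load at most $1$.
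\end{proof}

\subsection{Adding and refining layers}
A \textbf{digit layer} is a layer of the form $(Z,\pm\lambda^i)$. Let $P$ be a small partition, and let $\mathbf m\in\Z^P$ be a vector with at least one zero entry and with $\ell^p$-norm $|\mathbf m|_p=\tO(n)$. For $i\ge0$, $1\le k<\lambda$ and $\varepsilon=\pm1$, let $Z_{i,k,\varepsilon}$ be the set of $u\in P$ such that $m_u$ has sign $\varepsilon$ and the digit of $\lambda^i$ in $|m_u|$ is at least $k$. We put
\[
\lay{\mathbf m}=\prod_{i,k,\varepsilon}\lay{Z_{i,k,\varepsilon},\varepsilon\lambda^i}.
\]
This is a product of $O(\log n)$ digit layers of weight at most $|\mathbf m|_p$. It represents $\prod_ua_u^{m_u}$.

\begin{lemma}\label{lem:add}
Let $\Pi$ be a product of $\tO(1)$ words for digit layers of $a$, whose families lie in one admissible family. If $\Pi$ represents the identity, then $\Pi=1$ is cheap.
\end{lemma}
\begin{proof}
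Any two of the factors commute cheaply. To see this, cut their families into the intersection and the two differences, and use Lemma~\ref{lem:rules}(i) and (ii). So we may sort the $N=\tO(1)$ factors by increasing $i$.

Let $\mathbf m^{(t)}$ be the sum of the exponent vectors of the first $t$ factors, and suppose that factor $t$ has exponent $\pm\lambda^i$. The entries of $\mathbf m^{(t)}$ are at most $N\lambda^i$ in absolute value. They are divisible by $\lambda^i$, because the remaining factors add up to $-\mathbf m^{(t)}$. So $\mathbf m^{(t)}$ takes at most $2N+1$ values. Also $|\mathbf m^{(t)}|_p=\tO(n)$.

Let $\Pi_t$ be the product of the words $\lay{\{u:m^{(t)}_u=m\},m}$ over the nonzero values $m$. To multiply $\Pi_t$ by the next factor, cut all families along that factor's family, add the exponents, and reassemble. This reaches $\Pi_{t+1}$ in $\tO(1)$ cheap steps. The word $\Pi_N$ is empty.
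\end{proof}

\begin{lemma}\label{lem:refine}
Let $(Z,\pm\lambda^i)$ be a digit layer, and let $P$ be a small partition such that every cone of $Z$ is a union of cones of $P$. Then $\lay{Z,\pm\lambda^i}$ is cheaply equal to a word $v\Pi$. Here $v$ is a short $V$-word that maps the cones of $P$ canonically, and $\Pi$ is a product of at most $i+1$ words for digit layers, whose families consist of cones of $P$ inside $\bigcup Z$.
\end{lemma}
\begin{proof}
If $i\ge1$, Lemma~\ref{lem:rules}(ii) and (iv) give the cheap equation
\[
\lay{Z,\pm\lambda^i}=\lay{(Z\setminus P)X_a,\pm\lambda^{i-1}}\,\lay{Z\cap P,\pm\lambda^i}.
\]
The cones of $(Z\setminus P)X_a$ are again unions of cones of $P$, and the weight has not grown, as $q^{1/p}=\lambda$. Repeating this leaves one factor $\lay{Z_0,\pm1}$ on the left. Its sections at the cones of $P$ are $1$ or $a^{\pm1}$. So it equals $v\lay{Z',\pm1}$ in $\Gamma$, for some $Z'\subseteq P$ and some $v\in V_d$ with table $P$. By the last part of Lemma~\ref{lem:rules}, we can cheaply turn this into an equation of load at most $2$. It is then cheap by (F2).
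\end{proof}

\begin{definition}[normal form]
Let $P$ be a small table for $\gamma\in\Gamma$, with sections $\gamma|_u=a^{m_u}b^{m'_u}$. Suppose that at least one section is trivial and that $|\mathbf m|_p,|\mathbf m'|_p=\tO(n)$. We put
\[
\NF(\gamma,P)=v\,\lay{\mathbf m}_a\lay{\mathbf m'}_b,
\]
where $v$ is a short $V$-word that maps each $u\in P$ canonically onto $\gamma(u)$.
\end{definition}

\begin{corollary}\label{cor:refine}
If $P'$ is a small partition that refines $P$, then $\NF(\gamma,P)=\NF(\gamma,P')$ is cheap.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:refine} to the digit layers from right to left. For the first one use $P'$, and for each later one use the image of $P'$ under the earlier ones. These images refine $P$, since every digit layer preserves the cones of $P$. Move all the new $V$-words to the left by Lemma~\ref{lem:rules}(iii).

We obtain a short $V$-word, followed by $\tO(1)$ digit layers of $a$ and then $\tO(1)$ digit layers of $b$, all on $P'$. They avoid the cone of $P$ with trivial section. Their exponents add up to those of the sections of $\gamma$ on $P'$. Lemma~\ref{lem:add} and (F2) finish the proof.
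\end{proof}

\subsection{\texorpdfstring{Commuting $a$-layers with $b$-layers}{Commuting a-layers with b-layers}}
This is the only step that is not cheap. Here we must not lose any logarithms in the main term, so we begin with one explicit commutator.

Choose a permutation of $X$ that maps $X_a$ onto $X_b$, and let $\rho$ be a $V$-word that permutes the cones $ox$ accordingly. Define $V$-words by
\[
U_0=1,\qquad U_j=\rho\prod_{x\in X_a}f_{ox}U_{j-1}f_{ox}^{-1}.
\]
Then $U_j$ has length $O(q^j)$, is supported in $o$, and maps $oX_a^j$ canonically onto $oX_b^j$. Put
\[
R_j(m,m')=\bigl[a_o^{m\lambda^j},\,U_j^{-1}b_o^{m'\lambda^j}U_j\bigr].
\]
The two entries act as $a^m$ and $b^{m'}$ on the cones of $oX_a^j$, and trivially elsewhere. So this word represents the identity.

\begin{lemma}\label{lem:standard}
There is a constant $C$ such that, for all $j\ge0$, $M\ge1$ and $|m|,|m'|\le M$,
\[
\|R_j(m,m')=1\|=O(q^jM^2+j^Cq^{2j}).
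\]
\end{lemma}
\begin{proof}
Let $T_j$ be the largest of these areas, so that $T_0\le M^2$. Let $j\ge1$. At cost $O(M^2\lambda^{2j})$ we rewrite
\[
a_o^{m\lambda^j}=\prod_{x\in X_a}a_{ox}^{m\lambda^{j-1}},\qquad
\rho^{-1}b_o^{m'\lambda^j}\rho=\prod_{x\in X_a}b_{ox}^{m'\lambda^{j-1}} .
\]
By Lemma~\ref{lem:transp}, each $f_{ox}U_{j-1}f_{ox}^{-1}$ is a product of $O(q^j)$ transpositions of cones of length $O(j)$ inside $ox$. By Lemma~\ref{lem:load}, this rewriting costs $O(j^Cq^{2j})$.

The commutator is now a product of $O(M\lambda^j+q^j)$ factors of length $O(j)$, each supported in one cone $ox$. By Theorem~\ref{thm:general}, factors in different cones commute at cost $O(j^C)$. Sort them by $x$, and change the transpositions back into the original $V$-words. What remains is freely equal to the product of the words $f_{ox}R_{j-1}(m,m')f_{ox}^{-1}$. Hence
\[
T_j\le qT_{j-1}+O\bigl(j^C(M^2\lambda^{2j}+q^{2j})\bigr).
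\]
The series $\sum_ii^C(\lambda^2/q)^i$ converges, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:commute}
Let $P$ be small, and let $\mathbf m,\mathbf m'\in\Z^P$ have $\ell^p$-norm $\tO(n)$ and a common zero entry. Then
\[
\bigl\|\lay{\mathbf m}_a\lay{\mathbf m'}_b=\lay{\mathbf m'}_b\lay{\mathbf m}_a\bigr\|=O\bigl(|\mathbf m|_2^2+|\mathbf m'|_2^2\bigr)+\tO(n^2).
\]
\end{lemma}
\begin{proof}
We commute each factor $\lay{Z,\pm\lambda^i}_a$ with each factor $\lay{Z',\pm\lambda^{i'}}_b$. Consider first the pairs with $i'\le i$. By Lemma~\ref{lem:rules}(ii), only the parts on $Z\cap Z'$ need attention. Cut this intersection into $O(\log n)$ families $Y$ whose sizes are powers of $q$, and treat them separately.

Let $|Y|=q^j$, and let $c$ map $Y$ canonically onto $oX_a^j$. Then $U_jc$ maps $Y$ onto $oX_b^j$. With these choices, the commutator of the two layer words on $Y$ is conjugate to $R_j(\pm\lambda^i,\pm\lambda^{i'})$. Let $h\ge i'$ be the least integer with $\lambda^h\ge\lambda^i/\log n$. Cut the power of $a$ into $\lambda^{i-h}\le\log n$ equal pieces, and apply Lemma~\ref{lem:standard} to each with $M=\lambda^h$. The cost is
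\[
O(|Y|\lambda^{i+h})+\tO(n^2),\qquad\text{where}\quad\lambda^h\le\lambda^{i'}+\lambda^{i+1}/\log n .
\]
There are $O(\log n)$ factors $Z'$, and boundedly many for each $i'$. Summing over $Y$ and $Z'$ therefore gives $O(|Z|\lambda^{2i})+\tO(n^2)$. Every $u\in Z$ satisfies $\lambda^i\le|m_u|$, so summing over $Z$ gives $O(|\mathbf m|_2^2)+\tO(n^2)$. For the pairs with $i'>i$ we cut the power of $b$ instead, and get $O(|\mathbf m'|_2^2)+\tO(n^2)$.
\end{proof}

\section{Bounds on the Dehn functions}\label{sec:dehn}
Both upper bounds rely on the fact that the sections of a word of length $n$ have $\ell^p$-norm $O(n)$, for a suitable $p$. We postpone this estimate, and some facts about the lamplighter group, to Appendix~\ref{app}.

\subsection{Upper bounds}
\begin{theorem}\label{thm:upper1}
The Dehn function of $\Gamma_1(\lambda,\mu)$ is $O(n^{3-2/p})$.
\end{theorem}
\begin{proof}
For a word $w$ of length $n$, let $Q(w)$ be obtained from $P(w)$ by splitting every cone once. It has $O(n)$ cones, and the sections of $w$ at the cones ending in $e$ are trivial.

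The function $\nu(a^mb^{m'})=|m|$ satisfies the assumptions of Lemma~\ref{lem:lp}, with $\omega_x=1/\lambda$ on $X_a$ and $\omega_x=0$ elsewhere. The same goes for $|m'|$. So on any adapted partition with $O(n)$ cones, both exponent vectors of a word of length at most $n$ have $\ell^p$-norm $O(n)$. In particular $\NF(w,Q(w))$ is defined. We fix one such word for each $w$, and let $t(n)$ be the largest value of $\|w=\NF(w,Q(w))\|$ for $|w|\le n$.

Write $w=w_2w_1$ with $|w_1|,|w_2|\le\lceil n/2\rceil$, and put $Q=Q(w)$. Then $Q$ refines $Q(w_1)$, and $w_1(Q)$ refines $Q(w_2)$. We build a van Kampen diagram from five regions.
\begin{enumerate}
\item[\textbf{Region 1.}] Replace $w_1$ and $w_2$ by their normal forms. This costs at most $2t(\lceil n/2\rceil)$.
\item[\textbf{Region 2.}] Pass to $\NF(w_2,w_1(Q))\,\NF(w_1,Q)$. This is cheap by Corollary~\ref{cor:refine}.
\item[\textbf{Region 3.}] Move the $V$-word of the second normal form to the left. This is cheap by Lemma~\ref{lem:rules}(iii), and gives
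\[
v_2v_1\,\lay{\mathbf m_2}_a\lay{\mathbf m_2'}_b\lay{\mathbf m_1}_a\lay{\mathbf m_1'}_b .
\]
All four vectors lie in $\Z^Q$, have $\ell^p$-norm $O(n)$, and vanish at the cones ending in $e$.
\item[\textbf{Region 4.}] Commute $\lay{\mathbf m_2'}_b$ with $\lay{\mathbf m_1}_a$. H\"older's inequality gives
\[
|\mathbf m_1|_2^2\le|Q|^{1-2/p}|\mathbf m_1|_p^2=O(n^{3-2/p}),
\]
and likewise for $\mathbf m_2'$. By Lemma~\ref{lem:commute} the cost is $O(n^{3-2/p})+\tO(n^2)$.
\item[\textbf{Region 5.}] Add the vectors by Lemma~\ref{lem:add}, and replace $v_2v_1$ using (F2). This is cheap, and ends at $\NF(w,Q)$.
\end{enumerate}
As $3-2/p>2$, we get $t(n)\le2t(\lceil n/2\rceil)+O(n^{3-2/p})$. Therefore $t(n)=O(n^{3-2/p})$. If $w$ represents the identity, its normal form can be taken to be empty.
\end{proof}

For large exponents we can afford to write all labels out.

\begin{theorem}\label{thm:upper2}
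If $\alpha>2$, the Dehn function of $\Gamma_2(\lambda,\mu)$ is $O(n^\alpha+n^{4-2/\alpha}\log^6n)$. For $\alpha>2+\sqrt2$ this is $O(n^\alpha)$.
\end{theorem}
\begin{proof}
Let $w$ have length $n$ and represent the identity. By Lemmas~\ref{lem:flat} and~\ref{lem:load}, we pass to the circuit $H_n\cdots H_1$ at cost $O(n^3\log^6n)$. Halve the interval $\{1,\dots,n\}$ repeatedly, down to single points. For each interval $I$ that arises, multiply the labels of the blocks $H_t$ with $t\in I$ on each wire $u$. Let $H_I$ be a circuit that spells these products by shortest words, of lengths $\ell_u$. For $I=\{t\}$ we take $H_I=H_t$. For the whole interval, $H_I$ is empty.

The products are the sections of a subword of length $|I|$ on an adapted partition with $O(n)$ cones. By Lemma~\ref{lem:lamp}(iii), Lemma~\ref{lem:lp} applies with exponent $\alpha$. Together with H\"older's inequality it gives
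\[
\sum_u\ell_u^\alpha=O(|I|^\alpha+n),\qquad\sum_u\ell_u=O(|I|n^{1-1/\alpha}+n).
\]
Let $I_1$ and $I_2$ be the halves of $I$. To prove $H_{I_2}H_{I_1}=H_I$, sort the labels by wire using (M4), and then fill in the word on each wire. Since $A(\ell)=O(\ell^\alpha)$ by Lemma~\ref{lem:lamp}(iv), this costs
\[
O\bigl((|I|^2n^{2-2/\alpha}+n^2)\log^6n+|I|^\alpha+n\bigr).
\]
There are $O(n)$ intervals, with $\sum|I|^2=O(n^2)$ and $\sum|I|^\alpha=O(n^\alpha)$. As $3<4-2/\alpha$, the first bound follows. For $\alpha>2$, the inequality $4-2/\alpha<\alpha$ is equivalent to $\alpha>2+\sqrt2$.
\end{proof}

\subsection{Lower bounds}
For the lower bounds we record sections in a cover $\widetilde G$ of $G$. In the first family $\widetilde G$ is the free group on $a,b$. In the second it is $\langle a,b\mid b^2\rangle$. The rules of Section~\ref{subs:families} define sections of elements of $\widetilde G$, with values in $\widetilde G$.

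Every cone $u$ of length at least $3$ is regular for every generator $s$ of $\Gamma$, and we lift the section $s|_u$ to an element $\tilde s|_u$ of $\widetilde G$. If $s=g_o$ and $u=ou'$, the lift is $g|_{u'}$ computed in $\widetilde G$. In all other cases it is $1$. Call a cone \textbf{clear} for a word $w$ if it and all its successive images have length at least $3$. All but finitely many cones are clear. For a clear cone, multiplying the lifts gives an element $\tilde w|_u\in\widetilde G$ that maps to $w|_u$, and $\tilde w|_{ux}=(\tilde w|_u)|_x$.

The first bound is a signed area argument, of the kind used for central extensions in \cite{BMS}.

\begin{lemma}\label{lem:lower1}
The Dehn function of $\Gamma_1(\lambda,\mu)$ satisfies $\delta(n)\succeq n^{3-2/p}$.
\end{lemma}
\begin{proof}
The kernel of $\widetilde G\to\Z^2$ is the normal closure of $[a,b]$. Let $\ar$ be the signed area, that is, the conjugation-invariant homomorphism from this kernel to $\Z$ with $\ar([a,b])=1$. The map $r\mapsto\sum_x\ar(r|_x)$ is also a conjugation-invariant homomorphism. It takes the value $1$ on $[a,b]$, by the computation in Section~\ref{subs:families}. Hence
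\begin{equation}\label{eq:transfer}
\sum_{x\in X}\ar(r|_x)=\ar(r).
\end{equation}
For a word $w$ that represents the identity of $\Gamma$, put $\Omega(w)=\sum_{u\in P}\ar(\tilde w|_u)$, where $P$ is a partition into clear cones. By \eqref{eq:transfer}, this does not depend on $P$. Using sufficiently fine partitions, we see that $\Omega$ is additive and is unchanged by conjugation and by free reduction. It is bounded on the finitely many relators. So $|\Omega(w)|=O(\|w=1\|)$.

Take $w=R_j(m,m)$ with $m=(q/\lambda)^j$. It has length $O(q^j)$. The lifted sections of a $V$-word are trivial. So for $u\in X_a^j$ and long $u'$ we have $\tilde w|_{ouu'}=[a^m,b^m]|_{u'}$, and at all other long cones the lifted section is trivial. By \eqref{eq:transfer},
\[
\Omega(w)=q^jm^2=(q^j)^{3-2/p}.\qedhere
\]
\end{proof}

In the second family we count the cones on which a relation has not yet died.

\begin{lemma}\label{lem:lower2}
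If $\alpha>2$, the Dehn function of $\Gamma_2(\lambda,\mu)$ satisfies $\delta(n)\succeq n^\alpha$.
\end{lemma}
\begin{proof}
Let $\Delta$ be a van Kampen diagram for $w$ with $N$ cells. It has $O(N+|w|)$ vertices. Each vertex $y$ determines the element $\gamma_y\in\Gamma$ that is read from the base point to $y$. Call a cone $u$ \textbf{good} if, for every $y$, it is regular for $\gamma_y$ and $\gamma_y(u)$ has length at least $3$. If $u$ is not good, follow a path from the base point to the first vertex $y$ where this fails. There $\gamma_y(u)$ is a cone of length at most $2$. So only $O(N+|w|)$ cones are not good.

For a good cone $u$, label each edge of $\Delta$ by the lifted section at the image of $u$. If $\tilde w|_u\ne1$, then the product around some cell is nontrivial, because $\Delta$ is simply connected. That product is $\tilde r|_{\gamma_y(u)}$, where $r$ is the relator read from a vertex $y$ of the cell. By Lemma~\ref{lem:lamp}(ii), each relator has only finitely many nontrivial lifted sections. So every cell accounts for boundedly many cones $u$. Altogether, at most $O(N+|w|)$ clear cones satisfy $\tilde w|_u\ne1$.

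Now let $n=\lambda^k$ with $k\ge2$, write $b^{(j)}=a^jba^{-j}$, and put
\[
r=\bigl((ba)^{2n}a^{-2n}\bigr)^2=\bigl(b^{(0)}b^{(1)}\cdots b^{(2n-1)}\bigr)^2 .
\]
By Lemma~\ref{lem:lamp}(ii), $r$ is trivial in $G$. By Lemma~\ref{lem:lamp}(i), its section at each of the $(\lambda\mu)^k=n^\alpha$ words of length $k$ that avoid $e$ and $e'$ is $(b^{(0)}b^{(1)})^2$. This is nontrivial in $\widetilde G$. The word $w=r_o$ has length $O(n)$, so $n^\alpha=O(\|w=1\|+n)$.
\end{proof}

\subsection{Simple groups}
We use the following theorem of Nekrashevych \cite[Section 4]{Nek}: for every self-similar group $G$, the commutator subgroup of $V_d(G)$ is simple.

\begin{theorem}\label{thm:main}
The commutator subgroups of $\Gamma_1(\lambda,\mu)$ and $\Gamma_2(\lambda,\mu)$ are finitely presented simple groups. Their Dehn functions are equivalent to
\[
n^{3-2/\log_\lambda(\lambda^2+\lambda\mu)}\qquad\text{and}\qquad n^{1+\log_\lambda\mu},
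\]
respectively, where in the second case we assume that $1+\log_\lambda\mu>2+\sqrt2$. In particular, for every rational $\beta$ in $(2,3)\cup(2+\sqrt2,\infty)$ there is a finitely presented simple group with Dehn function equivalent to $n^\beta$.
\end{theorem}
\begin{proof}
In both families $G$ is contracting, by Lemma~\ref{lem:lamp}(iii) in the second case. So both groups are finitely presented. They are generated by involutions together with $a_o$ and $b_o$. The element $a_o$ is the product of an element of finite order and of $k$ conjugates $a_{ox}$ of $a_o$. Here $k=\lambda+\mu$ in the first family and $k=\mu$ in the second. Since $k\ge2$, the image of $a_o$ in the abelianisation has finite order. The same holds for $b_o$ in the first family, and in the second family $b_o$ is an involution.

So the commutator subgroup has finite index. It is therefore finitely presented with the same Dehn function, and it is simple by Nekrashevych's theorem. The Dehn functions are given by Theorems~\ref{thm:upper1} and~\ref{thm:upper2} and Lemmas~\ref{lem:lower1} and~\ref{lem:lower2}.

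If $\beta\in(2,3)$ is rational, write $2/(3-\beta)=r/s$ with positive integers $r>2s$. Take the first family with $\lambda=2^s$ and $\mu=2^{r-s}-2^s$. Then $q=2^r$ and $p=r/s$. If $\beta=r/s>2+\sqrt2$, take the second family with $\lambda=2^s$ and $\mu=2^{r-s}$.
\end{proof}

\appendix
\section{Technical lemmas}\label{app}
The first lemma extends the $\ell^p$-contraction of self-similar groups, studied by Nekrashevych and used for instance in \cite{MNZ}, to words in $V_d(G)$.

\begin{lemma}\label{lem:lp}
Let $p>1$, and let $\nu\colon G\to[0,\infty)$ satisfy $\nu(gh)\le\nu(g)+\nu(h)$. Suppose that there are numbers $\omega_x\in[0,1)$ and $C$ with
\[
\sum_{x\in X}\omega_x^p\le1\qquad\text{and}\qquad\nu(g|_x)\le\omega_x\nu(g)+C\quad(g\in G,\ x\in X).
\]
Then, for every word $w$ of length $n$ and every adapted partition $P$,
\[
N(w,P):=\Bigl(\sum_{u\in P}\nu(w|_u)^p\Bigr)^{1/p}=O(n+|P|^{1/p}).
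\]
\end{lemma}
\begin{proof}
Let $\omega_u$ be the product of the $\omega_x$ over the letters of $u$. By induction, $\nu(g|_u)\le\omega_u\nu(g)+C_1$ with $C_1=C/(1-\max_x\omega_x)$. Also $\sum_{u\in Q}\omega_u^p\le1$ for every partition $Q$. If $P'$ refines $P$, Minkowski's inequality therefore gives
\begin{equation}\label{eq:mink}
N(w,P')\le N(w,P)+C_1|P'|^{1/p}.
\end{equation}
Let $h(n)$ be the maximum of $N(w,P(w))$ over the words of length $n$. Cut such a word into halves, $w=w_2w_1$, and put $P=P(w)$. Subadditivity of $\nu$ gives
\[
N(w,P)\le N(w_1,P)+N(w_2,w_1(P)).
\]
The partitions $P$ and $w_1(P)$ have $O(n)$ cones, and they refine $P(w_1)$ and $P(w_2)$. By \eqref{eq:mink},
\[
h(n)\le h(\lfloor n/2\rfloor)+h(\lceil n/2\rceil)+O(n^{1/p}).
\]
Since $p>1$, this implies $h(n)=O(n)$. One more application of \eqref{eq:mink} proves the lemma.
\end{proof}

We end with the second family. Recall that $\widetilde G=\langle a,b\mid b^2\rangle$ and $b^{(j)}=a^jba^{-j}$. For $g\in\widetilde G$, let $\nu(g)$ be the number of letters $a^{\pm1}$ in its reduced word. For $g\in G$, let $\nu(g)$ be the minimum over its lifts. This function is subadditive, and the word length of $g$ is at most $2\nu(g)+1$. Part (ii) below is an instance of a general property of covers of contracting groups \cite{BGH}.

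\begin{lemma}\label{lem:lamp}
\begin{enumerate}
\item[(i)] The element $b^{(j)}$ fixes each letter $(i,k)$. Its section there is $b^{((j-i)/\lambda)}$ if $j\equiv i\pmod\lambda$, and is trivial otherwise.
\item[(ii)] An element of $\widetilde G$ is trivial in $G$ if and only if it is a product of elements $b^{(j)}$ in which every $j$ occurs an even number of times. In that case only finitely many of its sections are nontrivial in $\widetilde G$.
\item[(iii)] In $\widetilde G$ and in $G$, we have $g|_e=g|_{e'}=1$, and $\nu(g|_x)\le\nu(g)/\lambda+2$ for the other $\lambda\mu$ letters $x$.
\item[(iv)] If $\alpha>2$, then $A(\ell)=O(\ell^\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The power $a^t$ sends $(i,k)$ to $(i',k)$ with section $a^{(i+t-i')/\lambda}$, where $i'$ is the residue of $i+t$. This gives (i).

For (ii), write $g=b^{(j_1)}\cdots b^{(j_m)}a^t$. Call a word in $X$ active if it avoids $e$ and $e'$. Then $g$ fixes all active words if and only if $t=0$, so assume that $t=0$. The first coordinates of an active word of length $h$ are the base $\lambda$ digits of an integer $i<\lambda^h$. By (i), the section of $g$ at this word is the product of the elements $b^{((j_l-i)/\lambda^h)}$ over the $l$ with $j_l\equiv i\pmod{\lambda^h}$. It exchanges $e$ and $e'$ exactly when the number of factors is odd. Sections at inactive words are trivial. So $g$ acts trivially if and only if every class modulo every $\lambda^h$ contains an even number of the $j_l$. For large $h$, congruent $j_l$ are equal. This proves the criterion, and shows that all deep sections are then even powers of an involution.

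For (iii), write $g\in\widetilde G$ in the same form, with consecutive $j_l$ distinct. Then $\nu(g)$ is the length of the path $0,j_1,\dots,j_m,t$ in $\Z$. The section at $(i,k)$ is described by the path that starts at $i'$, visits the $j_l$ congruent to $i'$, and ends at $i+t$, translated by $-i'$ and divided by $\lambda$. Its length is at most $(\nu(g)+i+i')/\lambda$. For $G$, apply this to a minimal lift.

For (iv), let $B(\ell)$ be the maximum of $A(r)$ over the reduced words $r$ that are trivial in $G$ and satisfy $\nu(r)\le\ell$. Reducing a word costs at most its length, using the relator $b_o^2$. So it suffices to bound $B$. By Lemma~\ref{lem:descend} and (iii),
\[
B(4+y)\le\lambda\mu\,B(4+y/\lambda)+O(y^2)\qquad(y\ge1),
\]
and $B(5)\le1$ if $L$ is large. Since $\lambda\mu=\lambda^\alpha>\lambda^2$, we conclude that $B(\ell)=O(\ell^\alpha)$.
\end{proof}

\begin{thebibliography}{99}
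\bibitem{BMS} G.~Baumslag, C.~F.~Miller III and H.~Short, Isoperimetric inequalities and the homology of groups, \emph{Invent. Math.} 113 (1993).
\bibitem{BMa} J.~Belk and F.~Matucci, Conjugacy and dynamics in Thompson's groups, \emph{Geom. Dedicata} 169 (2014).
\bibitem{BGH} M.~G.~Benli, R.~Grigorchuk and P.~de la Harpe, Amenable groups without finitely presented amenable covers, \emph{Bull. Math. Sci.} 3 (2013).
\bibitem{Bir} J.-C.~Birget, The groups of Richard Thompson and complexity, \emph{Internat. J. Algebra Comput.} 14 (2004).
\bibitem{BB} N.~Brady and M.~R.~Bridson, There is only one gap in the isoperimetric spectrum, \emph{Geom. Funct. Anal.} 10 (2000), 1053--1070.
\bibitem{BBFS} N.~Brady, M.~R.~Bridson, M.~Forester and K.~Shankar, Snowflake groups, Perron--Frobenius eigenvalues and isoperimetric spectra, \emph{Geom. Topol.} 13 (2009).
\bibitem{Bri} M.~R.~Bridson, The geometry of the word problem, in \emph{Invitations to Geometry and Topology}, Oxford University Press, 2002.
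\bibitem{BM} M.~Burger and S.~Mozes, Lattices in product of trees, \emph{Publ. Math. IH\'ES} 92 (2000).
\bibitem{DSS} A.~C.~Dantas, T.~M.~G.~Santos and S.~N.~Sidki, Intransitive self-similar groups, \emph{J. Algebra} 567 (2021).
\bibitem{GubaFTV} V.~S.~Guba, Polynomial isoperimetric inequalities for Richard Thompson's groups $F$, $T$, and $V$, in \emph{Algorithmic Problems in Groups and Semigroups}, Birkh\"auser, 2000, 91--120.
\bibitem{GubaF} V.~S.~Guba, The Dehn function of Richard Thompson's group $F$ is quadratic, \emph{Invent. Math.} 163 (2006), 313--342.
\bibitem{LW} C.~Llosa Isenrich and J.~Weis, A Brown theorem for Dehn functions of graphs of groups, arXiv:2608.07191.
\bibitem{Lor} A.~Lorrain, The Dehn function of Thompson's group $V$ is at most sextic, arXiv:2608.03813.
\bibitem{MNZ} N.~Matte Bon, V.~Nekrashevych and T.~Zheng, Liouville property for groups and conformal dimension, preprint, 2023.
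\bibitem{Mig} M.~Migliorini, Thompson's group $T$ has quadratic Dehn function, \emph{Forum Math. Sigma} 13 (2025), e109.
\bibitem{Nek} V.~Nekrashevych, Finitely presented groups associated with expanding maps, in \emph{Geometric and Cohomological Group Theory}, London Math. Soc. Lecture Note Ser. 444, 2018; arXiv:1312.5654.
\bibitem{Ols} A.~Yu.~Olshanskii, Polynomially-bounded Dehn functions of groups, \emph{J. Comb. Algebra} 2 (2018), 311--433.
\bibitem{OAI} OpenAI, Finite algebraic envelopes and the Boone--Higman conjecture, preprint, 2026.
\bibitem{Rov} C.~E.~R\"over, Constructing finitely presented simple groups that contain Grigorchuk groups, \emph{J. Algebra} 220 (1999), 284--313.
\bibitem{SBR} M.~V.~Sapir, J.-C.~Birget and E.~Rips, Isoperimetric and isodiametric functions of groups, \emph{Ann. of Math.} 156 (2002).
\bibitem{Weis} J.~Weis, Polynomial filling functions of sublevel sets in $\mathrm{CAT}(0)$ cube complexes, arXiv:2610.06276.
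\bibitem{Young} R.~Young, The Dehn function of $\mathrm{SL}(n;\Z)$, \emph{Ann. of Math.} 177 (2013).
\bibitem{Zar} M.~C.~B.~Zaremsky, Finitely presented simple groups with at least exponential Dehn function, \emph{Michigan Math. J.}; arXiv:2305.15176.
\end{thebibliography}
\end{document}
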